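# Real rank zero without comparison or cancellation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple, separable, unital, approximately subhomogeneous C\*-algebra of real rank zero and stable rank one whose $K_0$-group is not weakly unperforated. Hence real rank zero does not imply $\mathcal Z$-stability for simple nuclear C\*-algebras. We also construct two further simple C\*-algebras of real rank zero. One contains both a finite and an infinite projection, and the other is stably finite but fails cancellation. In particular, the separativity problem has a negative answer for C\*-algebras of real rank zero and for exchange rings.

## 1. Introduction

Simple nuclear C\*-algebras can have perforated $K_0$ [V1], higher stable rank [V2], both finite and infinite projections [R1], and perforation that the Elliott invariant does not detect [T]. No such example was known to have real rank zero. This left four long-standing questions.

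1. Is every simple, separable, nuclear, non-elementary C\*-algebra of real rank zero $\mathcal Z$-stable [STW, Problem XXX]?
2. Is every simple C\*-algebra of real rank zero either stably finite or purely infinite [R1]?
3. Does every simple stably finite C\*-algebra of real rank zero have stable rank one?
4. Is every C\*-algebra of real rank zero, or more generally every exchange ring, separative [AGOP]? This asks whether $2a=a+b=2b$ implies $a=b$ in the Murray–von Neumann monoid.

See [ABCPV] for a recent account of questions 1 and 4.

The previous results were positive ones under extra hypotheses.

- Lin [L2] proved that simple unital AH algebras of real rank zero, stable rank one and weakly unperforated $K_0$ are tracially AF.
- Niu [N] used mean dimension to answer question 1 positively for unital AH algebras with diagonal maps, with no assumption on dimension growth.
- Ortega, Perera and Rørdam [OPR] answered question 2 positively under the corona factorization property. Rørdam [R2] showed that his nuclear example from [R1] does not have real rank zero.
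- The recent proofs of the Toms–Winter conjecture [O, EHSSTW, Th] reduce question 1 to strict comparison. By [O], real rank zero implies uniform property $\Gamma$ in the unital stably finite setting of question 1.

We answer all four questions negatively.

**Theorem A.** *There is a simple, separable, unital, approximately subhomogeneous C\*-algebra $A$ of real rank zero and stable rank one, with projections $p,q$ such that*
$$\tau(p)=\tfrac14,\quad \tau(q)=\tfrac12\quad\text{for every tracial state }\tau,\qquad p\not\precsim q .$$
*The class $x=[q]-[p]\in K_0(A)$ satisfies $2x>0$ and $x\not\ge0$. Thus $A$ is nuclear and satisfies the UCT, but it fails strict comparison and is not $\mathcal Z$-stable.*

**Theorem B.** *There are simple, separable, unital C\*-algebras $D_1,D_2$ of real rank zero with the following properties.*

1. *$D_1$ contains an infinite projection and a nonzero finite projection.*
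2. *$D_2$ has a faithful tracial state and projections $e,f,x$ with $e\oplus x\sim f\oplus x$ and $e\not\sim f$. In particular, $D_2$ is stably finite and does not have stable rank one.*

**Corollary C.** *There is a simple C\*-algebra of real rank zero, and hence an exchange ring, that is not separative.*

Three related questions are not settled here. Theorem A uses subhomogeneous building blocks, so it does not decide question 1 for AH algebras, the case raised in [N]. The algebras in Theorem B are not claimed to be nuclear. Corollary C does not decide separativity for von Neumann regular rings.

**Method.** Villadsen's Euler class obstruction, applied to a sum of $N$ independent copies of a bundle, survives the addition of a trivial bundle of rank proportional to $N$. On the other hand, a small perturbation of a sum of $N$ independent self-adjoint matrices has an approximate kernel that embeds in a trivial bundle of rank *independent of $N$*. So opening a spectral gap costs a negligible part of the obstruction.

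The estimate on the kernel adapts two classical devices: Livšic's triangular model, and the bound on eigenvalue multiplicities of a Jacobi matrix. We also use the Halmos dilation, Villadsen's twisted point evaluations [V2], and Rørdam's scheme of inductive limits of multiplier algebras [R1]. Real rank zero modulo errors of small *trace* was known for simple separable algebras of stable rank one [F]. Our errors are dominated by small *trivial bundles*, and this is what preserves the Chern classes.

## 2. Conventions

All base spaces are compact and metrizable. We write $\ell^\infty(Y,M_n)$ for the algebra of all bounded functions $Y\to M_n$. Ranges, spectral projections and polar decompositions are taken pointwise. An element $a$ is *supported on* a projection $P$ if $a=PaP$. Homomorphisms are \*-homomorphisms, and need not be unital.

For $a\in\ell^\infty(Y,M_n)$, define $a^{[N]}\in\ell^\infty(Y^N,M_{Nn})$ by
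$$a^{[N]}(y_1,\dots,y_N)=\operatorname{diag}(a(y_1),\dots,a(y_N)).$$

We identify continuous projections with vector bundles, and write $\theta_m$ for the trivial bundle of rank $m$. The Euler class is the rational top Chern class. By the Künneth formula, an external direct sum of bundles with nonzero Euler classes has nonzero Euler class.

**Lemma 2.1** (Villadsen's obstruction). *Let $\xi$ be a bundle with nonzero Euler class over a finite product of complex projective spaces. If there is an injective bundle map $\theta_s\to\xi\oplus\theta_m$, then $s\le m$.*

*Proof.* A complement of the image has rank $\operatorname{rank}\xi+m-s$ and has the same Chern classes as $\xi$. ∎

**Lemma 2.2.** *Let $u$ be a bounded matrix function and $b$ a continuous positive one, with $ub$ continuous. If $c$ is continuous and its range is pointwise contained in that of $b$, then $uc$ is continuous.*

*Proof.* By Dini's theorem, $b(b+\delta)^{-1}c\to c$ uniformly as $\delta\downarrow0$. Each $ub(b+\delta)^{-1}c$ is continuous. ∎

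## 3. The nuclear example

### 3.1. Building blocks

Let $F$ be a finite-dimensional C\*-algebra, possibly zero, and let
$$\alpha:C_0((-1,1),F)\to C(Y,M_n)$$
be a homomorphism. At each $y\in Y$, it is a direct sum of a zero representation and of irreducible representations of $F$ evaluated at points of $(-1,1)$. The same formula defines an extension
$$\bar\alpha:C([-1,1],F)\to\ell^\infty(Y,M_n).$$
We call the projection $P=\bar\alpha(1)$ the *wall*. It is usually discontinuous. Put
$$E=\{(c,g)\in C(Y,M_n)\oplus C([-1,1],F):\ cP=Pc=\bar\alpha(g)\},$$
$$I=\{(\alpha(h),h):\ h\in C_0((-1,1),F)\}.$$
Then $E$ is a unital C\*-algebra and $I$ is a closed ideal. We call $A=E/I$ a *block*, and write its elements as $[c,g]$.

For example, if $Y=[-2,2]$, $n=1$, $F=\mathbb C$ and $\alpha$ is extension by zero, then $A=C([-2,-1]\sqcup[1,2])$. In general only the subspace $P$ is cut out. This lets a projection change its rank along a connected space.

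There are homomorphisms
$$\rho[c,g]=(1-P)c,\qquad \partial[c,g]=(g(-1),g(1))\in F\oplus F,$$
where $\rho$ takes values in the corner $1-P$ of $\ell^\infty(Y,M_n)$. The pair $(\rho,\partial)$ is injective. Thus $A$ is separable and subhomogeneous, and an element is invertible exactly when both of its images are.

The ideal $J=\ker\partial$ consists of the classes $[c,0]$. We identify it, through $\rho$, with the continuous functions supported on $1-P$.

### 3.2. Moving $N$ walls into a space of bounded dimension

**Lemma 3.1.** *Let $\beta:C_0(-1,1)\to C(Y,M_n)$ be a homomorphism, and put $R=\bar\beta(1)$ and $t=\bar\beta(\mathrm{id})$. For every $N$ there is a self-adjoint contraction $T\in\ell^\infty(Y^N,M_{Nn+n})$, supported on $R^{[N]}\oplus1_n$, with the following properties. Functional calculus is taken in that corner.*

(a) *For every $g\in C[-1,1]$, the function $g(T)-(\bar\beta(g)^{[N]}\oplus0)$ is continuous.*

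(b) *$T^2(R^{[N]}\oplus0)=R^{[N]}\oplus0$.*

*Consequently there is a homomorphism $\gamma:C_0(-1,1)\to C(Y^N,M_n)$ with $h(T)=0\oplus\gamma(h)$.*

*Proof.* Let $b=\beta(\sqrt{1-\lambda^2})$. Its range is $R$, and $tb$ is continuous. Let $\mathcal D$ be the algebra of continuous functions supported on $R^{[N]}$. By Lemma 2.2, $\mathcal D$ is an ideal in $C^*(\mathcal D,R^{[N]},t^{[N]})$. Modulo $\mathcal D$, the element $t^{[N]}$ is a self-adjoint unitary. We first work in this algebra, whose unit is $R^{[N]}$.

Write $t_j=t(y_j)$ and $b_j=b(y_j)$. Define a block upper triangular matrix $Z$ by
$$Z_{jj}=t_j+ib_j^2,\qquad Z_{jk}=2i\,b_jb_k\quad(j<k).$$
The function $\lambda+i(1-\lambda^2)$ has no zero on $[-1,1]$, so $Z$ is invertible. Moreover,
$$Z=X+iL^*L,\qquad L=(b_1,\dots,b_N),\qquad X=X^*\in t^{[N]}+\mathcal D .$$
The continuous matrix $L$ has only $n$ rows.

Choose $0<\delta\le\frac12$ with $\|Z^{-1}\|\le1/(3\delta)$. Put
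$$f(\lambda)=\max(-1,\min(1,\lambda/\delta)),\qquad\chi=\sqrt{1-f^2}.$$
Choose a continuous $\kappa:\mathbb R\to[0,1]$ that equals $1$ on $[-\delta,\delta]$ and vanishes outside $(-2\delta,2\delta)$. Computing modulo $\mathcal D$ gives
$$f(X)-t^{[N]},\ \chi(X),\ \kappa(X)\in\mathcal D .$$

A nonzero vector $\xi$ in the range of $\kappa(X)$ satisfies $\|X\xi\|\le2\delta\|\xi\|<\|Z\xi\|$, so $L\xi\ne0$. Hence $|L\kappa(X)|$ and $\kappa(X)$ have the same range at every point. Take the polar decomposition $L\kappa(X)=w|L\kappa(X)|$ and put $v=w\kappa(X)$. Then $v$ is continuous by Lemma 2.2, and $v^*v=\kappa(X)^2$. Define
$$T=\begin{pmatrix}f(X)&\chi(X)v^*\\ v\chi(X)&-vf(X)v^*\end{pmatrix}.$$
Since $\kappa\chi=\chi$, we get
$$T^2=R^{[N]}\oplus v\,(\chi^2+f^2\kappa^2)(X)\,v^*\le1 .$$
So $T$ is a contraction and (b) holds.

By Lemma 2.2, $T-(t^{[N]}\oplus0)$ is continuous. By the same lemma, $t^{[N]}\oplus0$ multiplies the continuous functions supported on $R^{[N]}\oplus1_n$ into themselves. Polynomial approximation now shows that $g(T)-g(t^{[N]}\oplus0)$ is continuous. This gives (a), since $g(t^{[N]}\oplus0)=\bar\beta(g)^{[N]}\oplus g(0)1_n$.

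If $h(\pm1)=0$, then $h(T)$ is continuous by (a) and is supported on $0\oplus1_n$ by (b). ∎

### 3.3. The connecting maps

Let $A$ be a block with $F=\bigoplus_{s=1}^rM_{k_s}$, and let $e^s_{ij}$ be matrix units for $F$. The construction takes three inputs:

- a unital representation $\pi:A\to M_d$;
- a homomorphism $\beta_0:C_0(-1,1)\to J$, possibly zero;
- an integer $N\ge1$.

For $1\le s\le r$, put $\beta_s(h)=\alpha(h\,e^s_{11})$. For $0\le s\le r$, let $T_s$ and $\gamma_s$ be given by Lemma 3.1 applied to $\beta_s$. Put $k_0=0$ and
$$\mathbb C^{n'}=(\mathbb C^n)^N\oplus(\mathbb C^d\otimes\mathbb C^n)\oplus\bigoplus_{s=0}^rH_s,\qquad H_s=(\mathbb C^{k_s}\oplus\mathbb C^d)\otimes\mathbb C^n .$$
We call $(\mathbb C^n)^N$ the *main summand*. Operators on a summand are extended by zero. Note that
$$n'-Nn=n\Big((r+2)d+\sum_s k_s\Big)\quad\text{does not depend on }N. \tag{1}$$

Let $A'$ be the block over $Y^N$ with $F'=\bigoplus_{s=0}^rM_{k_s+d}$ and
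$$\alpha'(h\,z)=z\otimes\gamma_s(h)\ \text{ on }H_s\qquad(z\in M_{k_s+d},\ h\in C_0(-1,1)).$$
Its wall $P'$ lies in $\bigoplus_sH_s$. Therefore $A'$ contains a unital subalgebra
$$A^\circ=C(Y^N,M_{(N+d)n})\oplus F'.$$
Here the first summand lies in $J'$, and $z\in F'$ is identified with $[z\otimes1_n,z]$.

We now define a unital homomorphism $\varphi:A\to A'$. For $s\ge1$ put
$$U^s_{ij}=\bar\alpha(e^s_{ij})^{[N]}+e^s_{ij}\otimes1_n ,$$
where the second term acts on $\mathbb C^{k_s}\otimes\mathbb C^n\subset H_s$. These are matrix units. We regard $T_s$ as an element of the corner $U^s_{11}$. For $g=(g^s_{ij})\in C([-1,1],F)$, set
$$\Gamma(g)=\sum_{s=1}^r\sum_{i,j}U^s_{i1}\,g^s_{ij}(T_s)\,U^s_{1j}.$$
This is a homomorphism.

The difference $\Gamma(g)-\bar\alpha(g)^{[N]}$ is continuous. Indeed, the continuous positive element $\beta_s(1-\lambda^2)^{[N]}+e^s_{11}\otimes1_n$ has range $U^s_{11}$, and its product with $U^s_{i1}$ is continuous. So the claim follows from Lemma 3.1(a) and Lemma 2.2.

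Let $\Pi(a)$ act as $\pi(a)\otimes1_n$ on each of the $r+2$ copies of $\mathbb C^d\otimes\mathbb C^n$. For $(c,g)\in E$ with class $a$, define
$$c'=((1-P)c)^{[N]}+\Gamma(g)+\Pi(a),\qquad g'(\lambda)=\big(g^s(\lambda)\oplus\pi(a)\big)_{s=0}^r ,$$
where the term $g^0$ is absent. The three terms of $c'$ are homomorphisms whose units are orthogonal and sum to $1$. Their sum is continuous, because $(1-P)c=c-\bar\alpha(g)$.

At each point, the wall $P'$ is a sum of subspaces $(\mathbb C^{k_s}\oplus\mathbb C^d)\otimes\xi$, where $0\oplus\xi$ is an eigenvector of $T_s$ with eigenvalue $\lambda\in(-1,1)$. Such a subspace reduces $c'$, and $c'$ acts on it as $g^s(\lambda)\oplus\pi(a)$. Hence $(c',g')\in E'$.

If $(c,g)\in I$, then $a=0$ and $c'=\Gamma(g)=\alpha'(g')$, so $(c',g')\in I'$. Thus
$$\varphi[c,g]=[c',g']$$
is a well-defined unital homomorphism. The formulas also show:
$$\text{if $g$ is constant, then so is $g'$, and}\quad\varphi[c,g]=\big(c^{[N]}\oplus(\pi(a)\otimes1_n),\ g'\big)\in A^\circ. \tag{2}$$

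**Lemma 3.2.** *Let $A$ be a block, $a\in A$ and $\eta>0$. For each of the following statements, $\pi$ and $\beta_0$ can be chosen so that the statement holds for every $N$.*

(i) *If $a\neq0$, then $\varphi(a)$ is full in $A'$.*

(ii) *$\varphi(a)$ is within $\eta$ of an invertible element.*

(iii) *If $a=a^*$, then $\varphi(a)$ is within $\eta$ of a self-adjoint invertible element.*

*Proof.* A non-invertible element of a unital C\*-algebra is non-invertible in some irreducible representation. The irreducible representations of $A$ are finite-dimensional. In (i) and (ii) we take $\beta_0=0$.

(i) Choose $\pi$ with $\pi(a)\ne0$. The projection $\Pi(1)$ defines an element of $A^\circ$. Its product with $\varphi(a)$ is the element $\Pi(a)$ of $A^\circ$. This element is constant and is nonzero in every summand of $A^\circ$, so it is full in $A^\circ$.

(ii) After adding a scalar of modulus less than $\eta/2$, we may assume that $\partial a$ is invertible. It then has a logarithm in the finite-dimensional algebra $\partial(A)$. Hence $a=\exp(z)(1+j)$ with $z\in A$ and $j\in J$. It suffices to make $\varphi(1+j)$ a limit of invertible elements.

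If $1+j$ is invertible, any $\pi$ will do. Otherwise choose $\pi$ with $\pi(1+j)$ singular. Write $1+j=[c,1]$. By (2), after multiplication on both sides by constant unitaries of $A^\circ$, the element $\varphi(1+j)$ is a direct sum of $0_n\oplus c^{[N]}$ and constant matrices.

The constant matrices are limits of invertibles. To $0_n\oplus c^{[N]}$ add $\varepsilon$ times the cyclic shift of its $N+1$ blocks. A vector $(\xi_0,\dots,\xi_N)$ in the kernel then satisfies
$$\varepsilon\xi_1=0,\qquad c(y_k)\xi_k+\varepsilon\xi_{k+1}=0\quad(1\le k\le N),$$
where $\xi_{N+1}=\xi_0$. So the vector is zero, and the perturbed matrix is invertible.

(iii) Add a real scalar of modulus less than $\eta/4$ to $a$, to obtain $x=[c,g]$ with $\partial x$ invertible. Take $c$ and $g$ self-adjoint. We may assume that $x$ is not invertible.

Choose $0<\varepsilon<\eta/4$ so that the spectrum of $\partial x$ misses $[-\varepsilon,\varepsilon]$. Extend functions $h\in C_0(-1,1)$ by zero, and put
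$$\beta_0(h)=h(x/\varepsilon)\in J.$$
Then $R_0=\bar\beta_0(1)$ is the spectral projection of $\rho(x)$ for $(-\varepsilon,\varepsilon)$, and $t_0=\bar\beta_0(\mathrm{id})=R_0\rho(x)/\varepsilon$.

Choose $\pi$ with $\pi(x)$ singular. Let $K$ be the projection onto $\ker\pi(x)$, and let $\zeta$ be a unit vector in that kernel. The matrix $G=\pi(x)+\varepsilon K$ is invertible.

Regard $T_0$ as acting on the main summand together with $\zeta\otimes\mathbb C^n\subset H_0$. Put
$$x_1=\big[\varepsilon(T_0-t_0^{[N]}),\ \lambda\mapsto\varepsilon\lambda\,\zeta\zeta^*\big],$$
where the second component lies in the summand $s=0$ of $F'$. The first component is continuous by Lemma 3.1(a). The description of $P'$ above shows that $x_1\in A'$.

Let $x_2\in A^\circ$ equal $\varepsilon(K-\zeta\zeta^*)\otimes1_n$ on $H_0$ and $\varepsilon K\otimes1_n$ on the other copies of $\mathbb C^d\otimes\mathbb C^n$. Then $x'=\varphi(x)+x_1+x_2$ is self-adjoint and lies within $3\varepsilon$ of $\varphi(x)$. We check that it is invertible.

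Its boundary values are $g^s(\pm1)\oplus G$ for $s\ge1$, and $(\pm\varepsilon)\oplus G|_{\zeta^\perp}$ for $s=0$. All of these are invertible.

The matrix function representing $x'$ is the orthogonal sum of
$$((1-R_0)\rho(x))^{[N]},\qquad \varepsilon T_0,\qquad \Gamma(g),\qquad\text{and copies of }G\text{ and }G|_{\zeta^\perp}.$$
The first term acts on $(1-P-R_0)^{[N]}$, where it is bounded below by $\varepsilon$. Removing $P'$ removes every eigenspace of every $T_s$ with eigenvalue in $(-1,1)$, together with its translates under the matrix units. Hence
$$\operatorname{sp}\rho'(x')\subset\{|\lambda|\ge\varepsilon\}\cup\operatorname{sp}(\partial x)\cup\operatorname{sp}(G).$$
So $x'$ is invertible. ∎

### 3.4. Proof of Theorem A

Start with the block $A_1=C(S^2\times S^2,M_4)$, with $F=0$. Let $p$ be a constant projection of rank one. Let $q$ be the external direct sum of two Hopf projections. Its Euler class is nonzero.

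We build blocks $A_1\to A_2\to\cdots$ by §3.3, using one instance of Lemma 3.2 at each step. When $A_i$ has been built, add the following countably many tasks to a list, for all $k\ge1$:

- statement (i) for $(b-1/k)_+$, with $b$ in a countable dense subset of $(A_i)_+$;
- statement (ii) with $\eta=1/k$, for a countable dense subset of $A_i$;
- statement (iii) with $\eta=1/k$, for a countable dense subset of $(A_i)_{sa}$.

Order the tasks so that each is eventually applied to the current image of its element.

Let $N_i$ be the integer used at step $i$, and put $L_i=N_1\cdots N_{i-1}$, with $L_1=1$. The base space of $A_i$ is $(S^2\times S^2)^{L_i}$. Its matrix size is $4L_i+m_i$, where the first $4L_i$ coordinates are those that descend from $A_1$ through main summands only. We have $m_1=0$. By (1), the number $m_{i+1}-N_im_i$ is fixed before $N_i$ is chosen. We may therefore choose each $N_i$ so large that
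$$m_i<L_i\quad\text{for all }i. \tag{3}$$

Let $A$ be the limit. It has stable rank one and real rank zero by (ii) and (iii). Every nonzero closed ideal contains the nonzero image of one of the elements $(b-1/k)_+$, so $A$ is simple by (i).

By (2), the images of $p$ and $q$ in $A_i$ are represented by matrices
$$p_i=p^{[L_i]}\oplus(\text{constant}),\qquad q_i=q^{[L_i]}\oplus(\text{constant}).$$
The wall of $A_i$ is orthogonal to the first $4L_i$ coordinates.

Suppose that $p\precsim q$ in $A$. Then the same holds in some $A_i$. So there is a continuous matrix $c$ such that $c^*q_ic-p_i$ is supported on the wall. It follows that $q_ic$ is isometric on the range of $p^{[L_i]}\oplus0$. This gives an injective bundle map
$$\theta_{L_i}\to q^{[L_i]}\oplus\theta_{m_i},$$
contradicting (3) and Lemma 2.1. Hence $p\not\precsim q$.

Every tracial state of $A$ restricts to one on $A_1$, so $\tau(p)=\frac14$ and $\tau(q)=\frac12$. Stable rank one implies cancellation of projections, so $[q]-[p]\not\ge0$.

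The sum of two copies of the Hopf bundle over $S^2$ contains a trivial line bundle. Thus $2[q]-2[p]$ is the class of a rank two projection over $A_1$, and it is positive and nonzero in $K_0(A)$. Finally, a simple unital $\mathcal Z$-stable algebra has weakly unperforated $K_0$ [GJS], so $A$ is not $\mathcal Z$-stable. ∎

## 4. Almost continuous sequences

Theorem B uses infinite sums of copies of an algebra. A small fixed error, as in (3), would accumulate in such a sum. We therefore work with sequences of representations whose relative error tends to zero.

Call $a\in\ell^\infty(Y,M_n)$ *$(\delta,m)$-continuous* if there are a continuous $c:Y\to M_n$ and a continuous matrix $d$, with $n$ columns and at most $m$ rows, such that
$$\|(a(y)-c(y))\xi\|\le\delta\|\xi\|\qquad\text{whenever }d(y)\xi=0 .$$
Put
$$\omega(a)=\inf\{\delta>0:\ a\text{ and }a^*\text{ are }(\delta,\delta n)\text{-continuous}\}.$$
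Given a sequence $(Y_\nu,n_\nu)$, let $\mathcal C$ be the set of bounded sequences $a_\nu\in\ell^\infty(Y_\nu,M_{n_\nu})$ with $\omega(a_\nu)\to0$. We call these sequences *almost continuous*.

**Lemma 4.1.** *$\mathcal C$ is a unital C\*-algebra.*

*Proof.* Only closure under products needs proof. In the definition we may assume that $\|c\|\le\|a\|+2\delta$. Indeed, by compactness there is $\eta>0$ such that $\|c(y)\xi\|\le\|a\|+2\delta$ whenever $\|\xi\|\le1$ and $\|d(y)\xi\|\le\eta$. Now replace $c$ by $c(1+Rd^*d)^{-1}$ for a large scalar $R$. This does not change $c$ on $\ker d$.

Suppose that $a,a'$ are $(\delta,m)$-continuous, with such data $(c,d)$ and $(c',d')$. On $\ker d'\cap\ker(dc')$ we have
$$\|(aa'-cc')\xi\|\le\delta(\|a\|+\|a'\|+2\delta)\|\xi\| .$$
This subspace is cut out by at most $2m$ continuous rows. ∎

The number $\omega$ does not increase under pullback, under $a\mapsto a\oplus0$, or under $a\mapsto a^{[N]}$. So for any integers $N_\nu\ge1$, the map $(a_\nu)\mapsto(a_\nu^{[N_\nu]})$ is a unital homomorphism into the algebra of almost continuous sequences for $(Y_\nu^{N_\nu},N_\nu n_\nu)$. We call this map an *amplification*. We keep the same names for elements and for the algebra after amplifying.

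**Lemma 4.2.**

(i) *Let $p\in\mathcal C$ be a projection, $a\in p\mathcal Cp$ and $0<\varepsilon\le\frac16$. After an amplification there is $z\in p\mathcal Cp$ with*
$$\|z-a\|\le6\varepsilon,\qquad z^*z\ge\varepsilon^2p,\qquad zz^*\ge\varepsilon^2p. \tag{4}$$
*If $a=a^*$, we can take $z=z^*$.*

(ii) *Let $u\in\mathcal C$ be unitary. After an amplification, $u=e^{ih}vw^*v^*w$, where $v,w\in\mathcal C$ are unitary and $h\in\mathcal C$ is self-adjoint with $\|h\|\le4$.*

*Proof.* (i) Put $b=a+1-p$. First fix $N$. Let $S$ be the non-cyclic shift of $N$ blocks, and put
$$Z_\nu=b_\nu^{[N]}+\varepsilon(S+S^*).$$
Choose a pointwise unitary $w_\nu$ with $Z_\nu=w_\nu|Z_\nu|$. In the self-adjoint case take $w_\nu=\operatorname{sign}Z_\nu$, with $\operatorname{sign}0=1$. We claim that
$$\limsup_\nu\omega(w_\nu)\le1/N. \tag{5}$$

We drop the index $\nu$. The equations
$$(Z\xi)_j=\varepsilon\xi_{j-1}+b(y_j)\xi_j+\varepsilon\xi_{j+1},\qquad \xi_0=\xi_{N+1}=0,$$
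determine $\xi$ recursively from $\xi_1$ and $Z\xi$. Hence
$$\|\xi\|\le C(\|Z\xi\|+\|P_1\xi\|),$$
where $P_1\xi=\xi_1$ and $C$ depends only on $N$, $\varepsilon$ and $\|b\|$.

Choose a continuous $\kappa:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes beyond $1/(2C)$. The element $w(1-\kappa(|Z|))$ is the product of $Z$ and a continuous function of $|Z|$. So it is almost continuous. For the remaining part, the last inequality gives
$$\|w\kappa(|Z|)\xi\|\le2C\|P_1\kappa(|Z|)\xi\| .$$
Suppose that $\kappa(|Z|)$ is $(\delta,m)$-continuous with data $(c,d)$. Then the right side is at most $2C\delta\|\xi\|$ on $\ker d\cap\ker P_1c$. So $w\kappa(|Z|)$ is $(2C\delta,m+n)$-continuous. Since $\kappa(|Z|)$ is almost continuous, we may let $\delta\to0$ and $m/n\to0$ as $\nu\to\infty$. The same argument applies to $Z^*=w^*|Z^*|$. This proves (5).

Now let $N=N_\nu$ tend to infinity so slowly that $\omega(w_\nu)\to0$. After this amplification, both $w$ and $Z$ lie in $\mathcal C$. The element $y=Z+\varepsilon w=w(|Z|+\varepsilon)$ satisfies
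$$\|y-b\|\le3\varepsilon,\qquad\|y^{-1}\|\le1/\varepsilon.$$

Write $y$ as a $2\times2$ matrix with respect to $p$ and $1-p$. Then $\|y_{22}^{-1}\|\le2$. The Schur complement $z=y_{11}-y_{12}y_{22}^{-1}y_{21}$ has inverse $py^{-1}p$ in $p\mathcal Cp$, and
$$\|z-a\|\le3\varepsilon+18\varepsilon^2\le6\varepsilon.$$
It is self-adjoint if $a$ is.

(ii) Again fix $N$. Put $w_j=u(y_1)\cdots u(y_j)$ and $w=\operatorname{diag}(w_1,\dots,w_N)$. This is almost continuous by Lemma 4.1. For the cyclic block shift $v$,
$$vw^*v^*w=\operatorname{diag}\big(w_N^*u(y_1),u(y_2),\dots,u(y_N)\big).$$
Let $h$ be supported on the first block, with $e^{ih}=w_N$ there and $\|h\|\le4$. Then $u^{[N]}=e^{ih}vw^*v^*w$ and $\omega(h)\le1/N$. Let $N_\nu\to\infty$ slowly, as before. ∎

## 5. Towers of universal extensions

A *marked algebra* is a pair $(A,q)$, where $A$ is a separable, unital, residually finite-dimensional C\*-algebra and $q\in A$ is a projection.

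We define four kinds of *step* $(A,q)\to(A',q')$. Each step has parameters in $A$ and adjoins generators subject to relations. Projections called *new* are orthogonal to $1_A$ and to each other. In the first three kinds, $q'=q$.

**(S1)** The parameters are a projection $p$ and an element $a\in pAp$. Given $0<\varepsilon\le\frac16$, adjoin $z=pzp$ satisfying (4). In the *self-adjoint variant*, $a=a^*$ and we also require $z=z^*$.

**(S2)** The parameters are a projection $p$ and a unitary $u$ of $pAp$. Adjoin a new projection $p'$. In the corner $p+p'$, adjoin unitaries $v,w$ and a self-adjoint $h$ with $\|h\|\le4$ and $u+p'=e^{ih}vw^*v^*w$.

**(S3)** The parameters are projections $a,b$. Adjoin new projections $a',b'$ and an element $v$ with $v^*v=a+b'$ and $vv^*=b+a'$.

**(S4)** The parameter is a projection $g$. There are also external data: a marked algebra $(C,r)$, a projection $b\in C$, a unital finite-dimensional representation $\pi$ of $C$ with $\pi(b)\ne0$, and an integer $k>\operatorname{rank}\pi(r)$. Adjoin a copy of $C$ orthogonal to $A$, and elements $v_1,\dots,v_k$ with
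$$v_m=bv_mg,\qquad\sum_{m=1}^kv_m^*v_m=g .$$
Put $q'=q+r$. We call this step a *graft* of *weight* $(\dim\pi)/k$.

In each case, $A'$ is the separated completion of the \*-algebra freely generated by $A$ and the adjoined objects. The seminorm is the supremum over all finite-dimensional representations that satisfy the relations. It is finite because the relations bound the generators.

Thus $A'$ is separable and residually finite-dimensional. Its unit is $1_A$ plus the new projections, or $1_A+1_C$ for a graft. Any solution of the relations in a residually finite-dimensional C\*-algebra, such as $\mathcal C$, defines a homomorphism on $A'$.

Every finite-dimensional representation of $A$ extends to $A'$, possibly on a larger space:

- for (S1), use a polar decomposition;
- for (S2), take $p'=0$, $v=w=p$ and a logarithm of $u$;
- for (S3), let $a',b'$ be copies of $a,b$;
- for (S4), add enough copies of $\pi$.

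Hence $A\subset A'$.

Steps can be *copied*. Let $(\tilde A,\tilde q)$ be a marked algebra and $\sigma:A\to\tilde A$ a homomorphism. Perform the same step on $\tilde A$, with $\sigma$ applied to the parameters and all other data unchanged. Then $\sigma$ extends to $A'\to\tilde A'$, sending adjoined generators to adjoined generators. The extension sends $1_{A'}-1_A$ to $1_{\tilde A'}-1_{\tilde A}$, and $q'-q$ to $\tilde q'-\tilde q$.

Fix $A_0=C(S^2,M_2)$. Let $e\in A_0$ be a constant projection of rank one, and let $q_0=f$ be the Hopf projection. A *tower* is a sequence of steps
$$(A_0,q_0)\to(A_1,q_1)\to\cdots .$$
Let $B$ be its limit. The units $1_j$ of the algebras $A_j$ form an approximate unit for $B$. Since $q_j1_i=q_i$ for $j\ge i$, the projections $q_j$ converge strictly to a projection $Q\in M(B)$.

**Proposition 5.1.** *In every tower, $e\not\precsim Q$ in $M(B)$.*

*Proof.* A *model* of $(A_j,q_j)$ is a homomorphism $\psi=(\psi_\nu):A_j\to\mathcal C$, for some sequence $(Y_\nu,n_\nu)$, with three properties:

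- each $Y_\nu$ is a finite product of complex projective spaces;
- each $\psi_\nu(q_j)$ is continuous and has nonzero Euler class;
- each $\psi_\nu(e)$ is constant, and $\inf_\nu\operatorname{rank}\psi_\nu(e)/n_\nu>0$.

Amplification preserves models. So does padding with zeros that multiplies the matrix size by a fixed factor. The identity map gives a model of $(A_0,q_0)$. We show that each kind of step preserves the existence of a model.

For (S1), apply Lemma 4.2(i).

For (S2), amplify and apply Lemma 4.2(ii) to $\psi(u)+1-\psi(p)$. Double the matrix size and send $p'$ to $0\oplus(1-\psi(p))$. The isometry $\xi\mapsto(\psi(p)\xi,(1-\psi(p))\xi)$ has entries in $\mathcal C$. It carries the factorization to the required corner.

For (S3), triple the matrix size, and send
$$a'\mapsto e_{22}\otimes\psi(a),\qquad b'\mapsto e_{33}\otimes\psi(b),\qquad v\mapsto e_{21}\otimes\psi(a)+e_{13}\otimes\psi(b).$$

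For (S4), write $n=n_\nu$. Replace $Y_\nu$ by $Y_\nu\times(\mathbb{CP}^{k-1})^n$, and $\mathbb C^n$ by $\mathbb C^n\oplus(H_\pi\otimes\mathbb C^k)^n$. This multiplies the matrix size by a fixed factor. Let $L(x)$ be the projection of $\mathbb C^k$ onto the line $x$. Represent $C$ on the second summand by
$$c\mapsto\bigoplus_{l=1}^n\pi(c)\otimes L(x_l).$$
The image of $r$ has Euler class $\prod_lc_1(L(x_l))^{\operatorname{rank}\pi(r)}$. This is nonzero because $\operatorname{rank}\pi(r)\le k-1$. So the image of $q+r$ has nonzero Euler class.

Let $\zeta$ be a unit vector in the range of $\pi(b)$, and let $\epsilon_1,\dots,\epsilon_k$ be the standard basis of $\mathbb C^k$. Define continuous maps from the first summand to the second by
$$V_m\xi=\big(\xi_l\,\zeta\otimes L(x_l)\epsilon_m\big)_{l=1}^n .$$
Their ranges lie in the range of the image of $b$. Since $\operatorname{Tr}L(x)=1$, we have $\sum_mV_m^*V_m=1_n$. Send $v_m$ to $V_m\psi_\nu(g)$. This completes the induction.

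Now suppose that $e\precsim Q$. The implementing partial isometry $v=ve$ lies in $B$, so $q_jv\to v$ in norm. Hence $e\precsim q_j$ in $B$ for some $j$. After increasing $j$, there is $v\in A_j$ with $v^*v=e$ and $vv^*\le q_j$.

Take a model of $(A_j,q_j)$. For large $\nu$, the element $\psi_\nu(v)$ is $(\frac12,m)$-continuous for an integer $m<\operatorname{rank}\psi_\nu(e)$. Let $(c,d)$ be corresponding data. Then
$$\xi\mapsto(\psi_\nu(q_j)c\,\xi,\ d\xi)$$
is an injective bundle map from the trivial bundle $\psi_\nu(e)$ to $\psi_\nu(q_j)\oplus\theta_m$. This contradicts Lemma 2.1. ∎

To obtain traces we keep track of weights. Call a tower *$\mu$-light* if both of the following hold.

- In every step (S3), the two parameters have equal rank in each finite-dimensional representation of the algebra on which the step is performed.
- For every finite set of grafts, with weights $\lambda_i$ and parameters $g_i$, we have $\sum_i\lambda_ig_i\le\mu1$.

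**Lemma 5.2.** *If a tower is $\mu$-light with $\mu<1$, then $M(B)$ has a tracial state.*

*Proof.* We construct compatible traces $\tau_j$ on $A_j$. Each is a positive multiple of the trace of a finite-dimensional representation $\rho_j$. Start with a normalized point evaluation on $A_0$.

For (S1), (S2) and (S3), extend $\rho_j$ on the same space, sending new projections to zero. For (S3) this is possible because the parameters have equal rank.

For a graft, take $k$ copies of $\rho_j$ and $\operatorname{rank}\rho_j(g)$ copies of $\pi$. Let $v_m$ embed the range of $g$ in the $m$th copy of $\rho_j$ isometrically into the range of $b$. Divide the normalizing constant by $k$. The trace of the unit then increases by $\lambda\tau_j(g)$, where $\lambda$ is the weight.

It follows that $\tau_j(1_j)\le1+\mu\tau_j(1_j)$ for all $j$. So the $\tau_j$ define a nonzero bounded trace on $B$, and this extends to $M(B)$. ∎

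**Proposition 5.3.** *Given a tower with limit data $(B,Q)$ and given $\eta>0$, there are a tower with limit data $(\tilde B,\tilde Q)$ and a unital homomorphism $\varphi:M(B)\to M(\tilde B)$ such that:*

(a) *$\varphi(Q)=\tilde Q$ and $\varphi(e)\ge e$;*

(b) *$\varphi(b)$ is full in $M(\tilde B)$ for every nonzero projection $b\in B$;*

(c) *$M(\tilde B)$ has real rank zero;*

(d) *if the given tower is $\mu$-light, then the new one is $(\mu+\eta)$-light.*

*Proof.* Choose nonzero projections $b_t\in A_{j_t}$, for $t\ge1$, such that every nonzero projection of $B$ is equivalent to one of them. Choose unital finite-dimensional representations $\pi_t$ of $A_{j_t}$ with $\pi_t(b_t)\ne0$. Then choose integers $k_t>\dim\pi_t$ with
$$\sum_t(\dim\pi_t)/k_t\le\eta.$$

We build the new tower $(\tilde A_i,\tilde q_i)$ step by step. At time $i$ we also have finitely many homomorphisms $\sigma_l:A_{j(l)}\to\tilde A_i$, called *copies*. They have orthogonal ranges and satisfy
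$$\sum_l\sigma_l(1_{j(l)})=\tilde1_i,\qquad\sum_l\sigma_l(q_{j(l)})=\tilde q_i. \tag{6}$$
At time $0$ there is one copy, the identity map of $A_0$. Put $g_0=\tilde1_0$ and $g_i=\tilde1_i-\tilde1_{i-1}$.

Each step performs one of the following tasks.

1. Extend a copy $\sigma_l$ from $A_{j(l)}$ to $A_{j(l)+1}$, by copying the corresponding step of the given tower.
2. For a pair $(i,t)$, graft $(A_{j_t},q_{j_t})$ with data $b_t,\pi_t,k_t$ and parameter $g_i$. The grafted algebra gives a new copy $\sigma_{(i,t)}$.
3. Perform (S1) with $p=\tilde1_i$, with $\varepsilon\in\{\frac16,\frac17,\dots\}$, and with $a$ in a fixed countable dense subset of $\tilde A_i$. Do the same for the self-adjoint variant, with a countable dense subset of $(\tilde A_i)_{sa}$.
4. Perform (S2) with $p=\tilde1_i$ and with $u$ in a fixed countable dense subset of the unitary group of $\tilde A_i$.

Every task preserves (6) and creates only countably many further tasks. Order the tasks so that each one is performed once and each copy is extended infinitely often. In the limit we obtain homomorphisms $\sigma_l:B\to\tilde B$ with orthogonal ranges.

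(a) A copy created after time $i$ is orthogonal to $\tilde1_i$. So $\varphi(b)=\sum_l\sigma_l(b)$ converges strictly for every $b\in B$. By (6), $\varphi(1_j)\ge\tilde1_i$ when $j$ is large compared with $i$. Thus $\varphi$ is nondegenerate, and it extends to a unital homomorphism on $M(B)$.

Again by (6), $\varphi(Q)\tilde1_i=\tilde q_i$ for all $i$. Hence $\varphi(Q)=\tilde Q$. The initial copy gives $\varphi(e)\ge e$.

(b) Fix $t$. Let $v_{i,m}$, for $1\le m\le k_t$, be the elements adjoined in the graft $(i,t)$. For fixed $m$, these are contractions with mutually orthogonal left supports and mutually orthogonal right supports. Each $\tilde1_j$ annihilates all but finitely many of them on both sides. So $V_m=\sum_iv_{i,m}$ converges strictly, and
$$\sum_{m=1}^{k_t}V_m^*\varphi(b_t)V_m=\sum_ig_i=1 .$$

(c) By the tasks of type 3, the algebra $\tilde B$ has stable rank one and real rank zero. Its corners $\tilde1_i\tilde B\tilde1_i$ have stable rank one, so their $K_1$-groups are generated by their unitaries [Ri]. Therefore $K_1(\tilde B)$ is generated by unitaries of the algebras $\tilde A_i$. The tasks of type 4 give $K_1(\tilde B)=0$.

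We now apply Lin's theorem [L1]: *the multiplier algebra of a $\sigma$-unital C\*-algebra with real rank zero, stable rank one and trivial $K_1$ has real rank zero.*

(d) Every step (S3) of the new tower is a copy of such a step in the given tower, so it inherits the rank condition. Any finite set of grafts copied by $\sigma_l$ contributes at most $\mu\sigma_l(1_j)$ for some $j$. The copies are orthogonal, so the copied grafts together contribute at most $\mu1$. The $g_i$ are orthogonal, so the grafts of type 2 contribute at most $\eta1$. ∎

## 6. Proofs of Theorem B and Corollary C

Let $(a_0,b_0)=(e,0)$ for part 1, and let $(a_0,b_0)=(e,f)$ for part 2. Form the tower that uses only (S3). Its $j$th step has parameters $a_j,b_j$, and adjoins $a_{j+1},b_{j+1},v_j$ with
$$v_j^*v_j=a_j+b_{j+1},\qquad v_jv_j^*=b_j+a_{j+1}.$$
Write $(B_0,Q_0)$ for its limit data. Then $Q_0=f$. Put
$$x=\sum_{j\ge1}(a_j+b_j)\in M(B_0).$$
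The strictly convergent sum $\sum_jv_j$ shows that
$$a_0+x\sim b_0+x. \tag{7}$$

Apply Proposition 5.3 repeatedly, with $\eta=2^{-n-2}$ at level $n\ge0$. This gives towers with limit data $(B_n,Q_n)$, and a unital inductive limit
$$D=\varinjlim M(B_n).$$
By (c), $D$ has real rank zero.

*$D$ is simple.* A nonzero closed ideal of $D$ has nonzero preimage in some $M(B_n)$ with $n\ge1$. This preimage meets the essential ideal $B_n$, which has real rank zero. So it contains a nonzero projection of $B_n$. By (b), the ideal is all of $D$.

*We have $e\not\precsim f$ in $D$.* Otherwise the images of $e$ and $f$ would satisfy this subequivalence in some $M(B_n)$. By (a), the image of $f$ is $Q_n$, and the image of $e$ dominates the projection $e$ of the $n$th tower. This contradicts Proposition 5.1.

In particular $e\ne0$ in $D$. Also $f\ne0$ in $D$, since $e\precsim f\oplus f$ over $S^2$.

*Part 1.* Here (7) reads $e+x\sim x$, so $e+x$ is infinite. In a simple C\*-algebra, every projection is subequivalent to any infinite projection [C]. Since $e\not\precsim f$, the nonzero projection $f$ is finite.

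*Part 2.* The projections $e$ and $f$ have equal rank in every finite-dimensional representation of $A_0$. By induction, the relations force $a_j$ and $b_j$ to have equal rank in every finite-dimensional representation of $A_j$. So the first tower is $0$-light. By (d), all the towers are $\frac12$-light.

By Lemma 5.2, each $M(B_n)$ has a tracial state. By weak\* compactness, so does $D$. This trace is faithful because $D$ is simple, so $D$ is stably finite. Now (7) gives $e+x\sim f+x$, while $e\not\sim f$. Cancellation fails, and therefore the stable rank is not one.

Finally, every countable subset of a simple unital C\*-algebra of real rank zero lies in a separable simple unital subalgebra of real rank zero [B, §II.8.5]. Apply this to $e$, $f$, $x$ and the partial isometry in (7). The resulting algebras are $D_1$ and $D_2$. This proves Theorem B. ∎

*Proof of Corollary C.* In a separative monoid, $a+c=b+c$ implies $a=b$ whenever $c\le ka$ and $c\le kb$ for some $k$ [AGOP, Lemma 2.1]. In $D_2$, simplicity gives $[x]\le k[e]$ and $[x]\le k[f]$ for some $k$. So the Murray–von Neumann monoid of $D_2$ is not separative. A unital C\*-algebra of real rank zero is an exchange ring [AGOP, Theorem 7.2]. ∎
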